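\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\pp}{\mathsf p}
\newcommand{\ft}{\mathfrak t}

\title[Nucleation and growth in the Ising model]{The nucleation and growth limit of the metastable planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Glauber dynamics of the Ising model on $\bb Z^2$, at any subcritical temperature and with a small positive field $h$, started from the minus configuration. We prove that, as $h\downarrow0$, its decay is described by a Poisson process of nuclei which grow with a deterministic, direction dependent velocity. The relative errors, in the times and in the probabilities, vanish. In particular, isolated droplets have a convex growth shape, and the transformed fraction follows Avrami's cubic law while the droplets are dilute.
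\end{abstract}

\maketitle

\section{Introduction}

The pathwise approach to metastability \cite{cgov} and the potential theoretic approach \cite{bh} describe how a Markov chain leaves a deep well. Beltr\'an and Landim \cite{bl} formulate metastability as a limit theorem: the \emph{order}, the variable which records the current well, converges to a Markov chain on a finite set. They show that the process need not visit any particular configuration. It is enough that it loses memory inside a well much faster than it escapes. Bianchi and Gaudilli\`ere \cite{bg} obtain related results through quasi-stationary measures.

The standard physical example of metastability lies outside this framework. Consider the Ising model on $\bb Z^2$ below the critical temperature, start it in the minus phase, and apply a small field $h>0$. In infinite volume there is no well to exit. Droplets of the plus phase appear at many places, grow and merge, and the order is a random field. Since Kolmogorov, Johnson, Mehl and Avrami \cite{k,jm,av}, this field has been modelled by a Poisson process of nuclei which expand at a deterministic speed. See \cite{rtms} for a comparison with simulations of the Ising model.

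Schonmann and Shlosman \cite{ss} confirmed this picture on the logarithmic scale. They proved that the minus phase lasts for a time $\exp\{(\Gamma/3+o(1))/h\}$, where $\Gamma/h$ is the free energy of the critical Wulff droplet. Logarithmic asymptotics for a fixed field and vanishing temperature are given in \cite{ds,cm}. Gaudilli\`ere, Milanesi and Vares \cite{gmv} proved, at fixed temperature, that the transition time is asymptotically exponential in a box of side proportional to $1/h$. Such a box has room for one droplet and none for its later growth. These results leave open whether, in infinite volume, nucleation proceeds at a constant rate, and whether the droplets have a velocity or a shape.

In this article we derive the nucleation and growth model from the Glauber dynamics, at every subcritical temperature. Theorem \ref{main} states that there are a rate $I_h$ and a normal velocity $v_h(\cdot)$ for which the order behaves, up to vanishing relative errors, as the set grown with velocity $v_h$ from a Poisson process of intensity $I_h$. Theorem \ref{dilute} gives the growth shape and the cubic law. The growth is governed by a Hamilton--Jacobi equation whose Hamiltonian is not known to be convex, and we do not expect it to be convex at low temperature. The classical formula, which treats colliding droplets as independent, is therefore obtained as an inequality, with equality in the convex case.

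As in \cite{bl}, the main step is a loss of memory, which must now be local. The law of the process has a decreasing density with respect to the Gibbs measure. By the censoring inequality of Peres and Winkler \cite{pw}, this allows us to insert block updates in the dynamics at the price of a negligible change of time. We choose these updates so that, outside an event much rarer than nucleation, each region either forgets its past or acquires a permanent piece of the plus phase. The choice rests on a dichotomy for droplets of arbitrary shape (Section \ref{geo}) and on a large deviation bound valid for all decreasing densities (Section \ref{stat}). The updates are constructed in Sections \ref{blocks} and \ref{aux}. Section \ref{fronts} shows that planar fronts have a velocity, and Section \ref{end} concludes.

Several tools are borrowed. Growing a droplet through updates of thin sets comes from \cite{ss}, and the choice of a cheap section in a collar from the $L^1$ theory of phase coexistence \cite{biv}. The use of inner parallel sets in Lemma \ref{dich} imitates the Heintze--Karcher inequality. The reduction of a non-convex front to planar problems, with a martingale bound in the style of Kesten \cite{ke}, follows Armstrong and Cardaliaguet \cite{ac}; see also \cite{gg}. The final comparison is the doubling of variables of Crandall and Lions \cite{cl}.

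\section{Notation and results}

Fix $\beta>\beta_c$. For a finite $V\subset\bb Z^2$, let $\mu^\xi_{V,h}$ be the probability measure on the configurations equal to $\xi$ outside $V$ with weights
\[
\exp\Big\{\beta\sum_{\{x,y\}\cap V\ne\varnothing}\sigma_x\sigma_y+h\sum_{x\in V}\sigma_x\Big\},
\]
the first sum being over nearest neighbors. Let $\mu^\pm$ be the pure phases at $h=0$, and let $m^*=\mu^+(\sigma_0)$ and $b=2m^*$. Write $N=1/h$ and $\Box_R=[-R,R]^2\cap\bb Z^2$. Let $\tau$ be the surface tension, with $\beta$ included, and put
\[
W=\{x: x\cdot e\le\tau(e)\text{ for all unit vectors }e\},\qquad \Gamma=|W|/b .
\]

\smallskip\noindent{\bf A. The order.} Under $\bb P_h$, $\sigma_t$ is the heat-bath dynamics on $\bb Z^2$ with field $h$, started from the configuration with all spins $-1$. Each site $x$ is resampled at rate one according to $\mu^\sigma_{\{x\},h}$. The order at $x$ is
\[
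X(\sigma,x)=\one\Big\{\sum_{y\in x+\Box_{N^2}}\sigma_y>0\Big\}.
\]

\smallskip\noindent{\bf B. Nucleation and growth.} Let $v$ be a positive continuous function on the unit circle, and let $H(p)=|p|\,v(p/|p|)$. A Lipschitz function $w$ on $\bb R^2$ is a subsolution if $H(\nabla\varphi(x))\le1$ whenever $\varphi$ is smooth and $w-\varphi$ has a local maximum at $x$. For a locally finite set $\Pi\subset\bb R^2\times[0,\infty)$ of nuclei, the arrival time is
\[
u_\Pi(x)=\sup\{w(x): w\text{ is a subsolution},\ w(y)\le s\text{ for all }(y,s)\in\Pi\}.
\]
Thus $\{u_\Pi\le t\}$ is the set grown from $\Pi$ with velocity $v(e)$ at points with outer normal $e$. By Perron's method \cite{bcd}, if $\Pi\neq\varnothing$ then $u_\Pi$ is a non-negative subsolution with Lipschitz constant at most $1/\min v$. Moreover, $H(\nabla\varphi(x))\ge1$ at each local minimum $x$ of $u_\Pi-\varphi$ such that $(x,u_\Pi(x))\notin\Pi$.

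For a single nucleus $(y,s)$ we have $u_\Pi(x)=s+\sup\{p\cdot(x-y):H(p)\le1\}$. Indeed, affine functions with $H(p)\le 1$ are subsolutions, and every subsolution satisfies $H(\nabla w)\le 1$ almost everywhere. Hence this nucleus covers $x$ by time $t$ if and only if it belongs to the cone
\[
\mc C(x,t)=\{(y,s): 0\le s\le t,\ x-y\in(t-s)\mc K\},\quad
\mc K=\{x: x\cdot e\le v(e)\ \forall e\}.
\]

\smallskip\noindent{\bf C. Main results.}

\begin{theorem}\label{main}
For every $\beta>\beta_c$ there are numbers $I_h>0$ and positive continuous functions $v_h$, with
\[
\lim_{h\downarrow0}h\log I_h=-\Gamma,\qquad \lim_{h\downarrow0}h\,\sup_e|\log v_h(e)|=0,
\]
which have the following property. Let $u$ be the arrival time for the velocity $v_h$ and a Poisson process of intensity $I_h$, whose law is denoted by $\mathbf P_h$. Fix $n\ge1$ and $\epsilon\in(0,1)$. For all small $h$, all $x_1,\dots,x_n\in\bb Z^2$ and all $t_1,\dots,t_n\in[e^{\epsilon/h},e^{1/(\epsilon h)}]$,
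\begin{align*}
\bb P_h\big[\exists i: X(\sigma_{t_i},x_i)=1\big]&\ \ge\ (1-\epsilon)\,\mathbf P_h\big[\exists i: u(x_i)\le(1-\epsilon)t_i\big],\\
\bb P_h\big[\exists i: X(\sigma_{t_i},x_i)=1\big]&\ \le\ (1+\epsilon)\,\mathbf P_h\big[\exists i: u(x_i)\le(1+\epsilon)t_i\big].
\end{align*}
\end{theorem}

Let $\mc K_h$ and $\mc C_h$ be the shape and the cones of $v_h$, and let
$J_h=I_h\,|\bigcup_i\mc C_h(x_i,t_i)|$.

\begin{theorem}\label{dilute}
Uniformly over $x_i\in\bb Z^2$ and $t_i\in[e^{\epsilon/h},e^{(\Gamma/3-\epsilon)/h}]$,
\[
\bb P_h\big[\exists i: X(\sigma_{t_i},x_i)=1\big]=(1+o(1))\,J_h .
\]
In particular, $\bb P_h[X(\sigma_t,0)=1]=(1+o(1))\,I_h|\mc K_h|\,t^3/3$ in this range.
\end{theorem}

\begin{corollary}\label{kjma}
Uniformly in the range of Theorem \ref{main},
\[
\bb P_h\big[X(\sigma_{t_i},x_i)=0\text{ for all }i\big]\le e^{-J_h}+o(1).
\]
Equality holds along any sequence of fields for which $|p|\,v_h(p/|p|)$ is convex.
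\end{corollary}

\begin{remark}\rm
We do not compute $I_h$ and $v_h$ beyond their exponential order, and we do not prove that $v_h$, once normalized, converges. At zero temperature the mobility of an interface vanishes along the axes and not along the diagonals \cite{sp}. This is the reason to expect that convexity fails at low temperature, but we have no proof of it.
\end{remark}

\smallskip\noindent{\bf D. Results used.} Let $Q_t=[-t,t]^2$, and let $A_N=\bb Z^2\cap NA$ for $A\subset\bb R^2$. A \emph{droplet} is a bounded set of finite perimeter, considered up to null sets. Put
\[
\mc I(A)=\int_{\partial^*A}\tau(\mathbf n)\,d\mc H^1,\qquad \mc F(A)=\mc I(A)-b|A|,\qquad \|A\|=|A|+\mc I(A).
\]
Besides the FKG inequality we use three facts, valid for all $\beta>\beta_c$.

\smallskip\noindent{\bf (I1)} For a square $Q$, under $\mu^-_{Q_N,0}$ the measure $b^{-1}N^{-2}\sum_{x\in Q_N}(\sigma_x+m^*)\delta_{x/N}$ satisfies a large deviation principle in the weak topology, with speed $N$. The rate is $\mc I(A)$ at $\one_A\,dx$, for droplets $A\subset Q$, and is infinite elsewhere. This is the $L^1$ form of the Wulff construction \cite{biv,cp}; see \cite{cme} for the planar coarse graining.

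\smallskip\noindent{\bf (I2)} Under $\mu^-$, the origin belongs to a path of plus spins of diameter at least $l$ with probability at most $Ce^{-cl}$ \cite{ccs}.

\smallskip\noindent{\bf (I3)} For $t=e^{\lambda/h}$, $\bb E_h[\sigma_t(0)]$ tends to $-m^*$ if $0<\lambda<\Gamma/3$, and to $m^*$ if $\lambda>\Gamma/3$ \cite{ss}.

\smallskip
The constants $c$, $C$ depend only on $\beta$, unless otherwise stated. Estimates are asserted for $N$ large, the other parameters being fixed. Distances between sites are in the supremum norm. In the proofs we replace $\bb Z^2$ by a torus whose side is sent to infinity for each fixed $h$. All estimates are local and uniform in this side. Let $\mu$ be the Gibbs measure on the torus with field $h$.

\section{Subcritical and supercritical droplets}\label{geo}

The functional $\mc I$ is comparable to the perimeter. It is lower semicontinuous and submodular, and it does not increase under intersection with a convex set. It satisfies the Wulff inequality $\mc I(A)\ge2\sqrt{|W||A|}$, with equality for the sets $rW$. We refer to \cite{ma} for these facts and for compactness, slicing and the coarea formula.

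Fix a small $\theta>0$. A pair of droplets $A\to B$ is a \emph{move} if $|A\triangle B|\le\theta^2/2$ and $\mc F(B)\le\mc F(B')$ whenever $A\cap B\subset B'\subset A\cup B$. A droplet $A$ is \emph{supercritical} if, for every square $Q$ and every $\delta>0$, finitely many moves lead from $A$ to some $B$ with $|Q\setminus B|<\delta$. Otherwise it is \emph{subcritical}.

\begin{lemma}\label{dich}
There is $c_1=c_1(\beta)>0$ such that $\mc F(A)\ge c_1\|A\|$ for every subcritical $A$. Moreover, every droplet contained in $A$ can be reduced to an arbitrarily small area by a finite decreasing sequence of moves.
\end{lemma}

\begin{proof}
Start from $A$. For $R=1,2,\dots$, repeatedly add to the current droplet the subset of $Q_R$ of area at most $\theta^2/2$ which lowers $\mc F$ the most. Stop when no gain larger than $1/R$ is available, and call the result $A_R$. Each addition is a move. Since $A$ is subcritical, the complement of $G=\bigcup_RA_R$ has positive measure.

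Let $B$ be a droplet with $|B\setminus G|<\theta^2/2$. For large $R$ we have $\mc F(A_R\cup B)\ge\mc F(A_R)-1/R$, so that $\mc F(A_R\cap B)\le\mc F(B)+1/R$ by submodularity. By lower semicontinuity,
\begin{equation}\label{super}
\mc F(B\cap G)\le\mc F(B)\qquad\text{whenever } |B\setminus G|<\theta^2/2 .
\end{equation}

Let $Y$ be the closed set of points all of whose neighborhoods meet $G^c$ in positive measure, and let $d$ be the Euclidean distance to $Y$. Fix $r$ with $\mc F(rW)<0$. By the Wulff inequality, $rW$ is the only minimizer of $\mc F$ among its subsets. If $G$ contained a translate of $rW$, it would by \eqref{super} contain all nearby translates, and then the whole plane. Hence $d\le r_0$ for some $r_0=r_0(\beta)$.

Next, $|G\cap Y|=0$. Indeed, let $D_s$ be the disk of radius $s$ around a point of $Y$, and let $a(s)=|D_s\setminus G|>0$. For almost every small $s$, \eqref{super} with $B=D_s$ gives $\mc I(D_s\setminus G)\le Ca'(s)$. By the isoperimetric inequality $\sqrt a\le Ca'$, so that $a(s)\ge cs^2$. Thus no point of $Y$ is a density point of $G$.

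Fix a droplet $A'\subset A$ and $s>0$. Let $x_1,x_2,\dots$ be independent and uniform in the disk of radius $s$ around $x_0=0$. By Fubini's theorem, almost surely $\bigcap_i(G+x_i)=\{d>s\}$ up to a null set. Fix such a sequence, and insert further points of the disk so that consecutive translates of $G$ differ inside $A'$ by less than $\theta^2/2$. By \eqref{super}, the successive intersections of $A'$ with these translates are moves. Taking $s>r_0$ proves the second assertion, and shows that $\mc F(A)\ge0$. For general $s$ we obtain $\mc F(A\cap\{d>s\})\le\mc F(A)$.

Let $V(s)=|A\cap\{d>s\}|$, so that $V(0)=|A|$. By the coarea formula,
\[
V(s)\le C\int_s^{r_0}\mc I(A\cap\{d>t\})\,dt\le C\int_s^{r_0}\{\mc F(A)+bV(t)\}\,dt .
\]
Gronwall's lemma gives $|A|\le C\mc F(A)$. Since $\mc I(A)=\mc F(A)+b|A|$, the proof is complete.
\end{proof}

\section{Measures with a decreasing density}\label{stat}

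A law is \emph{admissible} if it has a decreasing density with respect to $\mu$. Given the spins $\xi$ outside a set $V$, such a law has a decreasing density with respect to $\mu^\xi_{V,h}$. For any fields and any event $E$ depending on the spins in $V$,
\begin{equation}\label{lip}
\mu^\xi_V(E)\le e^{C\#\{x\in\partial V:\,\xi_x\ne\xi'_x\}}\,\mu^{\xi'}_V(E),
\end{equation}
where $\partial V$ is the outer boundary.

\smallskip\noindent{\bf Profiles.} Let $k=\lfloor\log N\rfloor$. The \emph{mesh} is the set of sites with a coordinate in $k\bb Z$, and the \emph{cells} are the components of its complement. For a cell $\mathsf c$, let $s_{\mathsf c}(\sigma)$ be the mean of $\sum_{x\in\mathsf c}\sigma_x$ under $\mu^\sigma_{\mathsf c,0}$. Then $s_{\mathsf c}(\pm)=\pm(m^*+o(1))k^2$. The \emph{profile} $\pp_\sigma$ is the function equal to
\[
\tfrac12\{1+s_{\mathsf c}(\sigma)/s_{\mathsf c}(+)\}\in[0,1]
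\]
on the square of side $k/N$ which corresponds to $\mathsf c$. It is increasing in $\sigma$, it depends only on the mesh spins, and $\pp_{-\sigma}=1-\pp_\sigma$. Functions from a square to $[0,1]$, also called profiles, form a compact space in the weak topology. We write $p^-=p$ and $p^+=1-p$, so that $p^s$ is the density of the phase opposite to $s$.

To \emph{refresh} cells is to resample them from their Gibbs measures. Fields of order $1/N$ change the law of a cell by $o(1)$ in total variation, and are allowed in the next two formulas. Let $D$ be a finite union of rectangles, and let $\xi$, $\xi'$ be obtained from $\sigma$, $\sigma'$ by refreshing the cells which meet $D_N$. In a monotone coupling both lie between the refreshed constant configurations. Hence, for every measurable $B$,
\begin{equation}\label{ham}
E\,\#\{x\in D_N:\xi_x\ne\xi'_x\}\le N^2\Big\{\int_D\big(|\pp_\sigma-\one_B|+|\pp_{\sigma'}-\one_B|\big)+o(1)\Big\}.
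\end{equation}
By Hoeffding's inequality, except with probability $e^{-N^{3/2}}$,
\begin{equation}\label{mag}
N^{-2}\sum_{x\in D_N}(\xi_x+m^*)=b\int_D\pp_\sigma+o(1).
\end{equation}
Therefore (I1) holds for $\pp_\sigma$. By Varadhan's lemma, with a field $\phi(x/N)/N$, where $\phi$ is a step function, the rate becomes $\mc I(A)-b\int_A\phi$ minus its minimum. We set $\mc F(p)=\infty$ if $p$ is not the indicator of a droplet.

\begin{lemma}\label{screen}
There is $C_0=C_0(\beta)$ with the following property. Fix $t,\lambda\ge1$ and $a,a'>0$. Let $\pi'$ be the Gibbs measure on $(Q_{t+1})_N$ with minus boundary condition, field $(1-\lambda)h$ on $(Q_t)_N$ and no field elsewhere. Let $E$ be an increasing event depending on the spins in $(Q_{t+1/4})_N$. If $\nu$ has a decreasing density with respect to some $\mu^\xi_{(Q_{t+1})_N,h}$, then
\[
\nu\Big[E,\ \int_{Q_t}\pp\le a',\ \int_{Q_{t+1}\setminus Q_t}\pp\le a\Big]\le e^{N(\lambda ba'+C_0a)}\,\pi'(E)+e^{-N^{5/4}}.
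\]
\end{lemma}

\begin{proof}
Call the event $\mc B$ and the density $f$. Replace $f$ by its conditional expectation given the spins outside the cells contained in $(Q_{t+1})_N$. The new density is decreasing. By the FKG inequality in the cells, $\nu(\mc B)$ does not decrease. Now the cells are conditionally independent and Gibbs under $\nu$.

Let $V_j$, $1\le j\le J=\lfloor N/5\rfloor$, be distinct centered lattice squares between $(Q_{t+1/2})_N$ and $(Q_{t+3/4})_N$. Let $\pi^\eta_j$ be the Gibbs measure on $V_j$ with the fields of $\pi'$ and boundary condition $\eta$, and put $\phi_j(\eta)=\pi^\eta_j(E)$.

Condition on all spins except those of the cells contained in $(Q_{t+1}\setminus Q_{t+1/4})_N$. This determines whether $\mc B$ occurs; suppose that it does. Let $\zeta$ be obtained from the minus configuration by refreshing the same cells at zero field. Its law is dominated by $\pi'$, so that $E\phi_j(\zeta)\le\pi'(E)$. By \eqref{ham} and Markov's inequality, with probability at least $1/2$ we have $\phi_j(\zeta)\le4J\pi'(E)$ for all $j$, and $\sigma$ differs from $\zeta$ at no more than $8aN^2$ sites of $\bigcup_j\partial V_j$. These boundaries are disjoint. Hence, by \eqref{lip},
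\begin{equation}\label{sect}
\nu(\mc B)\le2\sum_j\nu\big[\mc B,\ \phi_j\le4J\pi'(E)e^{CaN}\big].
\end{equation}

Let
\[
Y_j=\lambda h\sum_{(Q_t)_N}(\sigma_x+m^*)+h\sum_{V_j\setminus(Q_t)_N}(\sigma_x+m^*).
\]
By \eqref{mag}, on $\mc B$ we have $Y_j\le y:=N(\lambda ba'+2ba)$, except with probability $2e^{-N^{3/2}}$. Given the spins $\eta$ outside $V_j$, the FKG inequality yields
\[
\nu[E,\ Y_j\le y\mid\eta]\le e^y\,\frac{\pi^\eta_j(f\one_E)}{\pi^\eta_j(fe^{Y_j})}\le e^y\phi_j(\eta)\,\frac{\pi^\eta_j(f)}{\pi^\eta_j(fe^{Y_j})}\,.
\]
The function $f$ does not depend on the cells contained in $V_j$. Given the other spins, the mean of $Y_j$ is at least $-o(N)$, because $\pp\ge0$. By Jensen's inequality the last ratio is at most $e^{o(N)}$. It remains to insert this bound in \eqref{sect}.
\end{proof}

A profile $p$ is \emph{supercritical} if $p\ge\one_A$ for some supercritical droplet $A$. It is \emph{$(s,K,m)$-tame}, where $s=\pm$, if $p^s\le\one_A$ on $Q_K$ for a droplet $A$ with $\|A\|\le m$. When $s=-$ we also require $A$ to be subcritical.

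\begin{corollary}\label{tri}
For every integer $K\ge1$ and every $m>0$ there is $K'>K$ with the following property. Assign an open neighborhood to each profile on $Q_{K'}$ which is supercritical or $(-,K,m)$-tame. Then a finite union $\mc U$ of these neighborhoods satisfies $\nu[\pp\notin\mc U]\le e^{-c_1mN/4}$ for every $\nu$ with a decreasing density with respect to some $\mu^\xi_{(Q_{K'})_N,h}$.
\end{corollary}

\begin{proof}
By compactness, it suffices to find for every other profile $p$ a neighborhood of probability at most $e^{-c_1mN/3}$. If $K'$ is large, independently of $p$, there is an integer $t\in[K,K')$ such that
\[
C_0\int_{Q_{t+1}\setminus Q_t}p\le\frac{c_1}2\max\Big\{m,\int_{Q_t}p\Big\},
\]
since otherwise $m+\int_{Q_t}p$ would grow geometrically. Either $\mc F(p\one_{Q_t})=\infty$, or $p\one_{Q_t}=\one_A$ with $A$ subcritical and $\|A\|>m$. By Lemma \ref{dich}, in both cases
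\begin{equation}\label{gain}
\mc F(p\one_{Q_t})-C_0\int_{Q_{t+1}\setminus Q_t}p\ \ge\ c_1m/2 .
\end{equation}

Apply Lemma \ref{screen} with $a'$ and $a$ slightly above the corresponding integrals of $p$. Take for $E$ the event that $\int_q\pp\ge\int_qp-\delta|q|$ for every square $q$ of a dyadic partition of $Q_t$. Bound $\pi'(E)$ by large deviations, using $\mc I(B\cap Q_t)\le\mc I(B)$. As the partition is refined and $\delta\downarrow0$, compactness and lower semicontinuity give neighborhoods of $p$ whose rate of decay is, up to an arbitrarily small error, at least
\[
\inf\Big\{\mc F(B)+\lambda b\Big(|B|-\int_{Q_t}p\Big): B\subset Q_t,\ \one_B\ge p\text{ on }Q_t\Big\}-C_0\int_{Q_{t+1}\setminus Q_t}p .
\]
As $\lambda\uparrow\infty$ the infimum tends to $\mc F(p\one_{Q_t})$, again by lower semicontinuity. We conclude by \eqref{gain}.
\end{proof}

\begin{lemma}\label{plus}
Let $K\ge2$ and $L\ge0$. A droplet $P\subset Q_{2K}$ whose free energy is within $L$ of the minimum over subsets of $Q_{2K}$ is $(+,K,C[L+K^2e^{-cK}])$-tame. It is supercritical if $K\ge C(1+L)$.
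\end{lemma}

\begin{proof}
Let $V(t)=|Q_t\setminus P|$. Comparing $P$ with $P\cup Q_t$ gives
\[
bV(t)+\mc I(Q_t\setminus P)\le L+CV'(t)
\]
for almost every $t<2K$. Hence $V-L/b$ grows exponentially once it is positive, and $V(K+1)\le L/b+CK^2e^{-cK}$. Take $A=Q_t\setminus P$ for some $t\in[K,K+1]$ with $V'(t)\le V(K+1)$. Finally, $\mc F(P)\le\mc F(Q_{2K})+L<0$ if $K\ge C(1+L)$, and Lemma \ref{dich} applies.
\end{proof}

\section{Block updates}\label{blocks}

To \emph{update} a set $S$ is to replace $\sigma$ by a sample of $\mu^\sigma_{S,h}$. We realize this as a random map, by running the heat-bath dynamics in $S$ from time $-\infty$ with fresh clocks and uniform variables. The map is increasing in $\sigma$, and its value decreases if some spins are frozen at $-1$. All configurations are updated with the same maps.

A set is \emph{thin} if its components have at most $\theta^2N^2$ sites. A \emph{scheme} is a finite sequence of updates of thin sets. A \emph{repertoire} is a family of at most $N^{C_*}$ schemes, each of length at most $C_*$ and supported in $\Box_{C_*N}$, where $C_*$ does not depend on $N$. It \emph{achieves} an event \emph{at cost $\gamma$} from a given state if one of its schemes does so with probability at least $e^{-\gamma N}$. Finite unions and concatenations of repertoires are repertoires. Under concatenation the costs add, up to $o(1)$, because there are only polynomially many choices for the second scheme.

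\begin{lemma}\label{move}
Let $A\to B$ be a move inside a square $Q$, with $A\triangle B\subset Q_t$ and $Q_{t+1}\subset Q$. For all $\gamma,\delta'>0$ there are $\delta>0$ and a repertoire, supported in $(Q_{t+1})_N$, which achieves $\int_Q|\pp-\one_B|\le\delta'$ at cost $\gamma$ from every $\sigma$ with $\int_Q|\pp_\sigma-\one_A|\le\delta$.
\end{lemma}

\begin{proof}
Let $E=A\triangle B$, which we may assume is not null. Tile the plane by squares $q$ of side $l$. Let $S_0$ be the union of those with $|E\cap q|>\kappa^2l^2$, and let $S_r$ be its $r$-neighborhood in the supremum norm. The relative isoperimetric inequality in the other tiles gives
\begin{equation}\label{rest}
|E\setminus S_0|\le C\kappa\, l\,\mc I(E).
\end{equation}
For fixed $\kappa$, both $S_0$ and $S_l$ converge to $E$ in measure as $l\downarrow0$, by Lebesgue's density theorem. We choose $\kappa$, then $l$, then $\delta$ small. The sets $V_j=(S_{j/N})_N$, $lN/4\le j\le lN/2$, are thin. Their boundaries are disjoint and lie in $(S_l\setminus S_0)_N$.

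Let $\pi=\mu^-_{Q_N,h}$. Let $\mc H$, $\mc O$ and $\mc E$ be the events that the integral of $|\pp-\one_B|$ over $Q$, over $Q\setminus S_l$ and over $S_0$, respectively, is at most $\delta$. As $l,\delta\downarrow0$, any limit of droplets in $\mc O$ agrees with $B$ outside $E$. By the definition of a move, lower semicontinuity and (I1), we get $\pi(\mc O)\le e^{\gamma N/4}\pi(\mc H)$.

Put $\phi_j(\xi)=\mu^\xi_{V_j,h}(\mc E)$. Since $\mc H\subset\mc O\cap\mc E$ and $\mc O$ does not depend on the spins in $V_j$,
\[
\pi[\mc H,\ \phi_j<e^{-\gamma N/2}]\le e^{-\gamma N/2}\pi(\mc O)\le e^{-\gamma N/4}\pi(\mc H).
\]
Thus a sample $\xi'$ of $\pi(\cdot\mid\mc H)$ satisfies $\min_j\phi_j(\xi')\ge e^{-\gamma N/2}$ with probability $1-o(1)$.

The law of $\xi'$ is invariant under refreshing the cells in $(Q_{t+1})_N$. Let $\xi$ be obtained from $\sigma$ by this operation. By \eqref{ham} and \eqref{rest}, there is $j$ such that the expected number of sites of $\partial V_j$ where $\xi$ and $\xi'$ differ is at most $C\kappa\mc I(E)N$. By Markov's inequality and \eqref{lip}, $\phi_j(\xi)\ge e^{-3\gamma N/4}$ with probability at least $1/3$, if $\kappa$ is small.

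The $j$-th scheme refreshes the cells and then updates $V_j$. If $\mc E$ occurs, then
\[
\int_Q|\pp-\one_B|\le2\delta+|S_l\setminus S_0|+|E\setminus S_l|\le\delta'.\qedhere
\]
\end{proof}

\smallskip\noindent{\bf Sweeps.} Let $w=\lfloor\theta N/3\rfloor$. For $j=0,1,2$, let $G_j$ be the set of sites with a coordinate congruent to $jw$ modulo $3w$. The components of the complements of these grids are called \emph{blocks}. A \emph{sweep} updates the blocks of $G_0$, then those of $G_1$, and then those of $G_2$.

Apply a sweep to two ordered configurations. A block $\Delta$ \emph{fails} if, right after its update, it contains a disagreement farther than $w/10$ from all disagreements on $\partial\Delta$. Then
\begin{equation}\label{three}
\text{after a sweep, each disagreement is within distance $w$ of a failed block.}
\end{equation}
Otherwise, tracing it back would give points of $G_2$, $G_1$ and $G_0$ within distance $w/5$ of one another. Two of them would lie on parallel lines, which is impossible.

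Let $\psi^s_\Delta(\sigma)$ be the probability, for a sweep started from $\sigma$, that right after its update $\Delta$ contains a path of spins $-s$ of diameter at least $w/20$. If the two configurations satisfy $s\sigma'\ge s\sigma$, then
\begin{equation}\label{fail}
P[\Delta\text{ fails}]\le N^2\psi^s_\Delta(\sigma).
\end{equation}
To see this for $s=-$, reveal the plus clusters of the upper sample which are adjacent to the disagreements on $\partial\Delta$, together with their outer boundaries. The conditional law of the rest is dominated by the lower Gibbs measure. So the probabilities of a plus spin at $x$ differ by at most the probability that $x$ lies in these clusters. In any monotone coupling this difference is the probability of a disagreement at $x$.

The function $\psi^s_\Delta$ is monotone. It involves a bounded number of updates, and depends only on the spins of the three grids near $\Delta$. By \eqref{lip}, changing one such spin multiplies it by at most $e^C$. Removing the field multiplies or divides it by at most $e^{C\theta^2N}$. Zero field sweeps preserve $\mu^s$. Hence, by (I2), there is $c_0=c_0(\beta)>0$ such that for all small $\theta$,
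\begin{equation}\label{psi}
\mu^s(\psi^s_\Delta)\le e^{-4c_0\theta N}.
\end{equation}
These properties also hold if the grids are shifted, or if only the blocks contained in a given square are updated. In the latter case \eqref{three} holds at distance at least $5w$ from the complement of the square.

\begin{lemma}\label{coal}
Let $\theta$ be small and let $Q$ be a square. There is a repertoire supported in $Q_N$ with the following property. If $\int_Q\pp^s_\sigma\le\theta^3$ and $s\sigma'\ge s\sigma$, then for one of its schemes, with probability at least $1/2$, each final disagreement is within distance $N/2$ of an initial one and within distance $N/2$ of $Q_N^c$.
\end{lemma}

\begin{proof}
A scheme refreshes the cells in $Q_N$, which gives a configuration $\xi$, and then sweeps the blocks in $Q_N$ with the grids shifted by $(i,i)$, $0\le i<3w$. Let $\zeta$ be obtained from the constant configuration $s$ by refreshing at zero field. By monotonicity and \eqref{psi}, $E\psi^s_\Delta(\zeta)\le e^{-4c_0\theta N}$.

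By \eqref{ham}, for some $i$ the configurations $\xi$ and $\zeta$ differ at no more than $C\theta^2N$ grid sites of $Q_N$, with probability at least $3/4$. By \eqref{fail}, some block fails with probability at most $1/4+N^3e^{C\theta^2N-4c_0\theta N}$. This is less than $1/2$ for small $\theta$, and \eqref{three} completes the proof.
\end{proof}

\begin{lemma}\label{repair}
Fix $m,m'\ge1$. For all large integers $K$ and all $\gamma>0$ the following hold.

\noindent{\rm (a)} For each supercritical droplet $A$ there are $\delta>0$ and a repertoire such that, if $\int_A(1-\pp_\sigma)<\delta$, the repertoire achieves at cost $\gamma$ that $\sigma$ and the plus configuration have the same image on $(Q_{2K+1})_N$.

\noindent{\rm (b)} Let $\|A\|\le m$, with $A$ subcritical if $s=-$. There are $\delta\in(0,1)$ and a repertoire with the following property. Suppose that $\int_{Q_K\setminus A}\pp^s_\sigma<\delta$, that $s\sigma'\ge s\sigma$, and that the disagreements in $(Q_K)_N$ are covered by $m'$ squares of side $N$. Then the repertoire achieves at cost $\gamma$ that, for some $t\ge2$, no disagreement is left in $(Q_t)_N$ and no spin has changed outside $(Q_t)_N$.
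\end{lemma}

\begin{proof}
(a) Put minus spins outside a polygonal approximation of $A$. This lowers $\sigma$ to a configuration whose profile is close to $\one_A$. Apply Lemma \ref{move} along a sequence of moves, choosing the tolerances from the last move backwards. By monotonicity, we achieve $\int_{Q_{2K+2}}(1-\pp)\le\theta^3$ from $\sigma$ at cost $\gamma/2$. Then apply Lemma \ref{coal} with $s=+$.

(b) If $K$ is large in terms of $m$, $m'$ and $\theta$, there is $i\in[2,K-6]$ such that $(Q_{i+5}\setminus Q_i)_N$ contains no disagreement, and such that the area and the perimeter of $A$ in $Q_{i+5}\setminus Q_i$ are less than $\theta^3/4$. By slicing, there is $t\in(i,i+1)$ for which both traces of $\one_A$ on $\partial Q_t$ vanish. Hence $\mc I$ is additive between $A\setminus Q_t$ and the subsets of $A\cap Q_t$.

It follows that $A\cap Q_t$ can be reduced to an area less than $\theta^3/4$ by moves which leave $(A\cap Q_K)\setminus Q_t$ in place. For $s=-$ this is Lemma \ref{dich}. For $s=+$ the droplet is $Q_K\setminus A$, and a subset $B$ of $A\cap Q_t$ left in the minus phase contributes $\mc I(B)+b|B|$ to its free energy. Intersecting $B$ with a slowly receding half-plane gives the required moves.

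As in (a), monotonicity allows us to assume that $\pp^s_\sigma$ is close to $\one_A$ on $Q_K$. By Lemma \ref{move} we achieve $\int_{Q_{i+4}}\pp^s\le\theta^3$ at cost $\gamma/2$, with updates in $(Q_{i+2})_N$. Each disagreement is now in $(Q_{i+2})_N$ or outside $(Q_{i+5})_N$. Lemma \ref{coal}, applied in $Q_{i+4}$, removes the former.
\end{proof}

Call a block \emph{$s$-risky} if $\psi^s_\Delta\ge e^{-c_0\theta N}$. By \eqref{psi}, this has probability at most $e^{-3c_0\theta N}$ under $\mu^s$.

\begin{lemma}\label{risk}
For small $\theta$ there are $K_1,c_2>0$, depending only on $\beta$ and $\theta$, such that for every block $\Delta$ containing the origin, and any position of the grids:

\noindent{\rm (a)} $\mu^-_{(Q_{K_1})_N,h}[\Delta\text{ is $+$-risky}]\le e^{-c_2N}$.

\noindent{\rm (b)} For any assignment of neighborhoods to the supercritical profiles, there is a finite union $\mc U$ of them such that $\nu[\Delta\text{ is $-$-risky},\ \pp\notin\mc U]\le e^{-c_2N}$ for every $\nu$ with a decreasing density with respect to some $\mu^\xi_{(Q_{K_1})_N,h}$.
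\end{lemma}

\begin{proof}
By Lemma \ref{screen} with $t=\lambda=1$,
\[
\nu\Big[\Delta\text{ is $-$-risky},\ \int_{Q_2}\pp\le\theta^3\Big]\le e^{-2c_0\theta N}.
\]
Part (b) follows from Corollary \ref{tri} with $K=2$ and $m=\theta^3/2$. After a global spin flip, the measure in (a) has field $-h$, and hence a decreasing density. So the same bound holds for it with the signs reversed. By (I1) and Lemma \ref{plus} with $L=c\theta^3$, the event $\int_{Q_2}(1-\pp)>\theta^3$ has exponentially small probability if $K_1$ is large.
\end{proof}

\section{The auxiliary dynamics}\label{aux}

\smallskip\noindent{\bf Parameters.} Fix a large $M$ and put $\theta=1/M$. We may assume $c_2\le\min\{c_0,1\}\theta$. Choose $m$ and $m'$ large, then $K\ge K_1$ large, and then $\gamma$ so small that
\[
r=\lceil e^{10\gamma m'N}\rceil\quad\text{satisfies}\quad r^{20}\le e^{c_2N}.
\]
Put $R=(r+1)N^2$, $\Lambda=(Q_{2K})_N$ and $\pi=\mu^-_{\Lambda,h}$.

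The conditions on $\pp_\sigma$ in Lemma \ref{repair} define monotone open neighborhoods of the supercritical and of the tame profiles. Corollary \ref{tri} and Lemma \ref{risk} select finitely many of them. By Lemma \ref{plus} with $L=3M$, finitely many of each kind cover the corresponding compact level set of the rate function of $\pi$. Call $\sigma$ \emph{fertile} if its profile is in a selected neighborhood of type (a), and \emph{$s$-good} if it is in a selected neighborhood of type (b) with sign $s$. These notions are defined at other sites by translating $\sigma$. Let $\mathfrak R$ be the union of the corresponding repertoires.

Each of the following events has probability at most $e^{-2MN}$.
\begin{itemize}
\item[(E1)] Under an admissible law, $\sigma$ is neither fertile nor $-$-good.
\item[(E2)] Under an admissible law, no site of $\Box_{4R}$ is fertile and more than $m'$ blocks in $\Box_{3R}$ are $-$-risky.
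\item[(E3)] Under a law which dominates $\pi$, $\sigma$ is not fertile or is not $+$-good.
\item[(E4)] More than $m'$ blocks in $\Box_{3R}$ are $+$-risky, under a law which dominates $\mu^-_{V,h}$ for every union $V$ of separated translates of $(Q_{K_1})_N$ centered in $\Box_{3R}$.
\end{itemize}
For (E1) and (E3) this is the choice of $m$ and $K$. For (E2) and (E4), among $m'$ blocks there are $n\ge m'/C(\theta)$ at mutual distances larger than $3K_1N$. By successive conditioning and Lemma \ref{risk}, the probability is at most $(CR^2e^{-c_2N})^n\le e^{-c_2Nn/2}$. This fixes $m'$, independently of $K$ and $\gamma$.

\smallskip\noindent{\bf The map $\Psi$.} Tile the lattice by squares whose side is a multiple of $3w$ between $20R$ and $21R$, and toss a fair coin for each square. In the squares with tails, each site independently, with probability $N^{-2}$, picks a uniform scheme of $\mathfrak R$ centered at that site. A scheme is executed if there is no other pick within distance $10C_*N$, where $C_*$ is the constant of $\mathfrak R$. Then a sweep is performed on the blocks which meet a square with heads. This defines a random increasing map $\Psi$, which transmits information over a distance at most $N^2$.

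We iterate independent copies of $\Psi$. Let $\Xi^z$ be the evolution started from the plus configuration in $z+\Lambda$, with the spins outside frozen at $-1$. Its law always dominates the translate of $\pi$.

\begin{lemma}\label{forget}
Each of the following holds with probability at least $1-e^{-MN}$.

\noindent{\rm (a)} From an admissible law, after $r$ steps the process either agrees on $\Box_{N^2}$ with the one started from minus, or dominates $\Xi^z$ for some $z\in\Box_{4R}$.

\noindent{\rm (b)} From a law which dominates $\pi$, after $r^3$ steps the process agrees on $\Box_{N^2}$ with the one started from plus.
\end{lemma}

\begin{proof}
The box $\Box_{5R}$ meets at most four squares of the tiling. Hence, with probability at least an inverse power of $N$, a step executes a prescribed scheme at a prescribed site of $\Box_{4R}$, and does nothing else near this site or near $m'$ other prescribed sites. By Lemma \ref{repair}(a), if the process is fertile at $z$, then with probability at least $e^{-2\gamma N}$ it dominates $\Xi^{z'}$ after the next step, for all $z'\in z+\Box_1$. Such a domination is permanent.

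(a) The law remains admissible, because updates are monotone and self-adjoint in $L^2(\mu)$. Call a configuration exceptional if it is fertile at no site of $\Box_{4R}$, and yet is not $-$-good at some site of $\Box_R$ or has more than $m'$ $-$-risky blocks in $\Box_{3R}$. By (E1) and (E2), an exceptional configuration occurs in the first $r$ steps with probability at most $r^6e^{-2MN}$.

Stop when the configuration is exceptional, or dominates some $\Xi^z$ with $z\in\Box_{4R}$, or has no disagreement in $\Box_R$ with the process started from minus. We claim that, from any state, we stop within $m'+2$ steps with probability at least $e^{-5\gamma m'N}$.

As soon as a site of $\Box_{4R}$ is fertile, we use the first paragraph. Suppose that this does not happen and that no configuration is exceptional. First ask for heads on all four squares. By \eqref{fail}, with probability at least $1/2$ only risky blocks fail in $\Box_{3R}$. By \eqref{three}, the disagreements in $\Box_{2R}$ are then covered by $m'$ squares of side $N$. In each later step, ask for a scheme of Lemma \ref{repair}(b) centered at a disagreement in $\Box_R$, and for no other pick near these squares. With probability at least $e^{-2\gamma N}$ this clears one square and creates no new disagreement near the others. Disagreements from outside $\Box_{2R}$ travel at most $(m'+2)N^2$ meanwhile. This proves the claim.

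Therefore we fail to stop within $r$ steps with probability at most $e^{-N^2}$. Agreement on $\Box_R$ at some step up to $r$ implies agreement on $\Box_{N^2}$ at step $r$.

(b) By (E3), outside an event of probability $r^6e^{-2MN}$, at all steps the process is fertile at $0$ and each $\Xi^z$, $z\in\Box_{4R}$, is fertile at $z$. By the first paragraph, the set of $z$ such that the process dominates $\Xi^z$ grows by one layer every $r$ steps, up to an error $e^{-N^2}$. It covers $\Box_{4R}$ before step $r^3-r$.

During the last $r$ steps the process dominates $\max_{z\in\Box_{4R}}\Xi^z$, to which (E3) and (E4) apply. So, up to a similar error, it is $+$-good throughout $\Box_R$ and has at most $m'$ $+$-risky blocks in $\Box_{3R}$. Repeat the argument of (a) with $s=+$, omitting the fertile alternative.
\end{proof}

\smallskip\noindent{\bf Censoring.} The heat-bath dynamics in a set of $n$ sites has relaxation time at most $e^{C\sqrt n}$, for any boundary condition. Indeed, removing $C\sqrt n$ edges splits the set into parts of at most $2n/3$ sites \cite{lt}. This changes the Poincar\'e constant by at most a factor $e^{C\sqrt n}$, and one concludes by tensorization and induction. Hence running the dynamics in a thin set for a time $T_0=e^{C\theta N}$ reproduces its update, with an error $e^{-N^2}$ per component.

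Let $T=r^4T_0$, and let $\Phi$ be the following random map: apply $\Psi$ once, run the heat-bath dynamics for a time $T$, and then apply $\Psi$ another $r+r^3$ times. Let $\Phi_j$, $j\ge0$, be independent copies, and let $\eta_j=\Phi_j\circ\dots\circ\Phi_1(-)$.

We now let $M=M(N)$ tend to infinity slowly enough for all the previous estimates to hold. An event is \emph{negligible} if its probability is at most $e^{-AN}$ for every fixed $A$ and all large $N$. We have $T=e^{o(N)}$. Put $\rho=\lceil T^2\rceil$, which we may assume exceeds $N^5$. The law of $\Phi$ is periodic, with period at most $\rho$. Outside a negligible event, the spin $\Phi(\sigma)_x$ depends, simultaneously for all $\sigma$, only on the spins and the randomness within distance $\rho$ of $x$.

\begin{lemma}\label{censor}
Let $g_1,\dots,g_n$ be decreasing functions with values in $[0,1]$, each depending on a translate of $\Box_{N^2}$. Let $0=t_0\le\dots\le t_n$ and $0=j_0\le\dots\le j_n\le e^{O(N)}$. If $t_i-t_{i-1}\le(j_i-j_{i-1})T$ for all $i$, then
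\[
\bb E_h\prod_ig_i(\sigma_{t_i})\ge E\prod_ig_i(\eta_{j_i}).
\]
If $t_i-t_{i-1}\ge(j_i-j_{i-1})(1+h)T$ for all $i$, the reverse inequality holds up to a negligible error.
\end{lemma}

\begin{proof}
We argue as in \cite{pw,fk}. An update $\mathsf E_S$ is self-adjoint and preserves the non-negative decreasing functions, and so does multiplication by $g_i$. For such functions $f,g$, the FKG inequality gives $\mu(f\,\mathsf E_Sg)\le\mu(fg)$. The initial density is decreasing. Hence inserting an update in a fixed sequence of updates and multiplications lowers the expectation. Both dynamics are mixtures of such sequences, which gives the first assertion.

For the second, replace each thin update in $\Phi$ by the dynamics in that set for a time $T_0$. This has a negligible effect in the domain of dependence of the $g_i$. The result is a censored heat-bath dynamics in which each $\Phi_j$ lasts at most $(1+h)T$.
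\end{proof}

\smallskip\noindent{\bf The locked set.} Let $L_j=\Phi_j(-)$ and $U_j=\Phi_j(+)$. For a set of sites $B$, the \emph{process started from $B$ at step $j_0$} has law $\mu^-_{B+\Lambda,h}$ at step $j_0$, and evolves with the maps $\Phi_j$, $j>j_0$. We denote it also by $\eta_j$. Its law is admissible, and $L_j\le\eta_j\le U_j$ for $j>j_0$. The \emph{main process} above is the case $B=\varnothing$, $j_0=0$. Define $\mc S_{j_0}=B$ and
\begin{align*}
\mc S_j&=\{z:\eta_j=U_j\text{ on }z+\Lambda\},\qquad j>j_0,\\
\mc N_j&=\{z:\Phi_j(L_{j-1})=U_j\text{ on }z+\Lambda\},\qquad j\ge1.
\end{align*}
If $z\in\mc N_j$ we call $(z,j)$ a \emph{nucleus}. We evaluate this event using only the randomness within distance $4\rho$ of $z$, which is a negligible modification. The field of nuclei is then stationary in $j$, periodic in $z$, and independent at distances larger than $10\rho$. Let $q=\max_zP[z\in\mc N_1]$.

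\begin{proposition}\label{rules}
Uniformly in $B$ and $j\ge j_0$, the failure of any of the following inclusions at a given site is negligible:
\begin{gather}
\{x:\eta_{j+1}(x)\ne L_{j+1}(x)\}\subset\mc S_{j+1}+\Box_\rho,\label{r1}\\
\mc S_j+\Box_1\ \subset\ \mc S_{j+1}\ \subset\ (\mc S_j+\Box_{3\rho})\cup\mc N_{j+1},\qquad \mc N_{j+2}\subset\mc S_{j+2}.\label{r2}
\end{gather}
Up to negligible errors,
\begin{equation}\label{r3}
P[X(U_j,x)=1]=1,\qquad P[X(L_j,x)=1]\le\rho^2q .
\end{equation}
Finally, $q=e^{-(\Gamma+o(1))N}$.
\end{proposition}

\begin{proof}
Domination of a translate of $\pi$ is preserved by all updates. Thus Lemma \ref{forget}(b), applied to the last $r^3$ maps $\Psi$ in $\Phi_{j+1}$, shows that the evolution of any earlier configuration whose law dominates the translate of $\pi$ to $z$ agrees with $U_{j+1}$ on $z+\Box_{N^2}$.

Apply this to $U_j$ restricted to $z+\Lambda$, with minus spins outside, or to the initial configuration if $j=j_0$. This gives the first inclusion in \eqref{r2}.

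If $\eta_{j+1}(x)\ne L_{j+1}(x)$, there was a disagreement within distance $r^3N^2$ of $x$ before the last $r^3$ maps. By Lemma \ref{forget}(a), applied to the preceding $r$ maps, the process then dominated some nearby $\Xi^z$. The first paragraph, applied to $\Xi^z$, gives \eqref{r1}. The second inclusion in \eqref{r2} follows from \eqref{r1}, or from the initial condition, and from locality. The third follows from monotonicity.

The law of $U_j$ dominates a product of translates of $\pi$. By (I1), the mean magnetization per site under $\pi$ exceeds $m^*/2$ if $K$ is large. Hoeffding's inequality gives the first part of \eqref{r3}.

Suppose that $L_j$ is fertile at no site of $x+\Box_{2N^2}$. By (E1) it is $-$-good there, so the average of its profile is at most $C(m+1)/K^2$, which is small. Given the mesh, an admissible law is dominated by the Gibbs measures of the cells. By Hoeffding's inequality, $X(L_j,x)=0$ outside a negligible event. On the other hand, if $L_j$ is fertile at $z$, then the first map $\Psi$ in $\Phi_{j+1}$ produces a configuration above $\Xi^z$ with probability at least $e^{-2\gamma N}$, and then $z\in\mc N_{j+1}$. This proves \eqref{r3}.

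Fix a small $\epsilon>0$. Suppose that $q\ge e^{-(\Gamma-4\epsilon)N}$ along a subsequence, and let $j=\lfloor e^{(\Gamma/3-\epsilon)N}\rfloor$. With high probability there is a nucleus in $\Box_{j/2}\times[2,j/2]$, so that $\eta_j(0)=U_j(0)$ for the main process. Since $EU_j(0)\ge m^*$, this contradicts Lemma \ref{censor} and (I3).

Suppose instead that $q\le e^{-(\Gamma+4\epsilon)N}$, and let $j=\lfloor e^{(\Gamma/3+\epsilon)N}\rfloor$. With high probability there is no nucleus in $\Box_{4\rho j}\times[1,j]$, so that $\eta_j(0)=L_j(0)$. But Lemma \ref{censor} and (I3) give $\liminf E\eta_j(0)\ge m^*$ and $\limsup EL_j(0)\le-m^*$.
\end{proof}

From now on we work in space-time regions of size $e^{O(N)}$, and we discard the negligible event that locality, \eqref{r1} or \eqref{r2} fails somewhere in the region.

\section{Planar fronts}\label{fronts}

Put $\ell=\rho^{10}$ and $R_0=\rho^{12}$. Let $\ft(x)$ be the first $j$ with $x\in\mc S_j$. By \eqref{r2}, $\ft$ is $1$-Lipschitz. For $n\le2\ell$, let $g_n(B)=E[\ft(0)\wedge n]$ for the process started from $B$ at step $0$.

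\begin{lemma}\label{comp}
Let $\eta$ be a process as above, let $j\ge j_0$, and let $B$ be a set determined by the history up to step $j$. Let $\eta'$ be the process started from $B$ at step $j'$, and let $\ft'$ be its arrival time.

\noindent{\rm (a)} If $B\cap\Box_{R_0}\subset\mc S_j+\Box_{8\rho}$ and $j'=j+10\rho$, then $\ft(0)\wedge(j'+2\ell)\le\ft'(0)$.

\noindent{\rm (b)} If $(\mc S_j+\Box_{4\rho})\cap\Box_{R_0/2}\subset B$, $j'=j<\ft(0)$ and $\mc N_{j+1}\cap\Box_{R_0}=\varnothing$, then $\ft'(0)\wedge(j+2\ell)\le\ft(0)$.
\end{lemma}

\begin{proof}
In (a), $\eta'_{j'+1}=L_{j'+1}$ outside $B+\Box_{2\rho}$. By \eqref{r2}, $\eta_{j'+1}=U_{j'+1}$ on the part of $B+\Box_{2\rho}$ inside $\Box_{R_0/2}$. Hence $\eta'_{j'+1}\le\eta_{j'+1}$ on $\Box_{R_0/2}$.

In (b), by \eqref{r1} and \eqref{r2}, $\eta_{j+1}=L_{j+1}$ on $\Box_{R_0/2}\setminus B$, while $\eta'_{j+1}=U_{j+1}$ on $B$. Hence $\eta_{j+1}\le\eta'_{j+1}$ on $\Box_{R_0/2}$.

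In both cases the order persists on $\Lambda$ for $2\ell$ steps, because $\rho\ell\ll R_0$.
\end{proof}

In particular,
\begin{equation}\label{glip}
g_n(B)\le g_n(B')+C\rho\qquad\text{if }B'\cap\Box_{R_0}\subset B+\Box_{8\rho}.
\end{equation}

\begin{lemma}\label{conc}
Start the process from any set $B$ at step $0$, and let $\bar\ft=\ft(0)\wedge2\ell$. Outside a negligible event, $\bar\ft\le g_{2\ell}(B)+\rho^7$. If there is no nucleus in $\Box_{2R_0}\times[1,2\ell]$, then also $\bar\ft\ge g_{2\ell}(B)-\rho^7$.
\end{lemma}

\begin{proof}
Let $\mc G_j$ be generated by $\eta_0,\Phi_0,\dots,\Phi_j$, and put
\[
Z_j=E[\bar\ft\mid\mc G_j],\qquad Y_j=P[\mc N_{j+1}\cap\Box_{2R_0}\ne\varnothing\mid\mc G_j].
\]
The variable $Y_j$ is a function of $\Phi_j$. So the $Y_j$ are independent, and $EY_j\le e^{-cN}$.

Put $A_j=j+g_{2\ell-j}(\mc S_j+\Box_{4\rho})$ if $j<\bar\ft$, and $A_j=\bar\ft$ otherwise. By Lemma \ref{comp}, outside a negligible event,
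\[
A_j-1-2\ell Y_j\le Z_j\le A_j+C\rho .
\]
By \eqref{r2} and \eqref{glip}, $A_{j+1}-A_j\le C\rho$. Moreover, $A_{j+1}-A_j\ge-C\rho$ if $\mc N_{j+1}\cap\Box_{2R_0}=\varnothing$.

Let $\tilde Z_j=Z_j\vee(A_j-1)$. Then $|\tilde Z_j-A_j|\le C\rho$ and $0\le\tilde Z_j-Z_j\le2\ell Y_j$. The increments $D_j=\tilde Z_{j+1}-\tilde Z_j$ therefore obey the same two bounds as those of $A_j$, with a larger $C$. Let $\hat D_j$ be $D_j$ truncated to $[-C\rho,C\rho]$. Since $Z_j$ is a martingale,
\[
\big|E[\hat D_j\mid\mc G_j]\big|\le\min\{C\ell Y_j+\ell^{-1},\,C\rho\}.
\]
By independence, outside a negligible event at most $N$ indices $j<2\ell$ have $Y_j>\ell^{-2}$. So these conditional means add up to at most $C\rho N$ in absolute value. By Azuma's inequality, $|\sum_j\hat D_j|\le\rho^7/2$ outside a negligible event.

Finally, $\sum_jD_j=\bar\ft-g_{2\ell}(B)+O(\rho)$. We always have $D_j\le\hat D_j$, with equality in the absence of nuclei.
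\end{proof}

For a unit vector $e$, let
\[
\bb H_e=\{y\in\Box_{R_0}:y\cdot e\le-\ell\},\qquad a(e)=g_{2\ell}(\bb H_e).
\]
By \eqref{r2} and the bound on $q$, $\ell/(5\rho)\le a(e)\le\ell+3$. By \eqref{glip}, $|a(e)-a(e')|\le C\rho$ if $|e-e'|\le1/R_0$. Define $v(e)$ by letting $\ell/v(e)$ be the average of $a$ over the arc of length $1/R_0$ centered at $e$. Then $v$ is continuous,
\[
\tfrac12\le v\le6\rho,\qquad |\ell/v(e)-a(e)|\le C\rho .
\]

\begin{proposition}\label{planar}
Outside a negligible event, the main process satisfies the following for all $e$, and for all $(x,j)$ in a given region of size $e^{O(N)}$.

\noindent{\rm (a)} If $\mc S_j\supset x+\bb H_e$, then $\ft(x)\le j+\ell/v(e)+2\rho^7$.

\noindent{\rm (b)} If $\mc S_j\cap(x+\Box_{R_0})\subset x+\bb H_e$, and there is no nucleus in $(x+\Box_{2R_0})\times(j,j+2\ell]$, then $\ft(x)\ge j+\ell/v(e)-2\rho^7$.
\end{proposition}

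\begin{proof}
For $x=0$, combine Lemmas \ref{comp} and \ref{conc}, taking $B=\bb H_e$ in (a) and $B=\bb H_e+\Box_{4\rho}$ in (b), and use \eqref{glip}. These lemmas hold with any center $x$. By periodicity, \eqref{glip} and the Lipschitz property of $\ft$, the means then change by $O(\rho)$. There are only polynomially many sets $\bb H_e$ in terms of $\rho$, so a union bound applies.
\end{proof}

\section{Proofs of the main results}\label{end}

We measure time in steps, and define $H$ and $u_\Pi$ with the velocity $v$. Let $\ell_1$ be a multiple of the period of $\Phi$ between $\rho^{30}$ and $2\rho^{30}$.

\begin{lemma}\label{double}
Fix $\epsilon\in(0,1)$. Let $\rho^{31}\le t\le e^{O(N)}$ and $\mc D=Q_{4tR_0}\times[0,4t]$. Outside a negligible event, the main process satisfies the following for every locally finite $\Pi$.

\noindent{\rm (a)} If each point of $\Pi\cap\mc D$ is within distance $\ell_1$ of a nucleus $(z,j)$ with $j\ge2$, then $\ft(0)\wedge3t\le(1+\epsilon)u_\Pi(0)+20\ell_1$.

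\noindent{\rm (b)} If each nucleus in $\mc D$ is within distance $\ell_1$ of $\Pi$, then $u_\Pi(0)\wedge2t\le(1+\epsilon)\ft(0)+20\ell_1$.

\noindent The same holds with any other site in place of the origin.
\end{lemma}

\begin{proof}
Write $u=u_\Pi$, which is $2$-Lipschitz. Note that $\epsilon\ell/v(e)\gg\rho^7$.

(a) Let $\tilde\ft=\ft\wedge3t$. Suppose that the maximum over $x\in\bb Z^2$ and $y\in\bb R^2$ of
\[
\tilde\ft(x)-(1+\epsilon)u(y)-\frac{|x-y|^2}{2R_0^2}-\frac{|x|}{R_0}
\]
exceeds $20\ell_1$. Let $(x,y)$ be a maximizer and put $p=(x-y)/R_0^2$. Then $|p|\le4$ and $(y,u(y))\in\mc D$. If this point belonged to $\Pi$, the nearby nucleus would give $\ft(x)\le u(y)+3\ell_1$, which is impossible. Hence $H(p)\ge1+\epsilon$.

Varying $x$, we find $\tilde\ft(x')\le\tilde\ft(x)+p\cdot(x'-x)+3$ on $x+\Box_{R_0}$. With $e=p/|p|$, it follows that $\mc S_j\supset x+\bb H_e$ for
\[
j=\lceil\tilde\ft(x)-(1+\epsilon)\ell/v(e)\rceil+3 .
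\]
Proposition \ref{planar}(a) gives $\ft(x)<\tilde\ft(x)$, a contradiction. So the maximum is at most $20\ell_1$, and we evaluate the function at $x=y=0$.

(b) Let $\tilde u=\varphi(u)$, where $\varphi$ is smooth, $0<\varphi'\le1$, $\varphi<3t$, and $\varphi(s)=s$ for $s\le2t$. Then $\tilde u$ is a subsolution, by the homogeneity of $H$. If $\Pi$ is empty, take $\tilde u=3t$. Suppose that the maximum of
\[
\tilde u(y)-(1+\epsilon)\ft(x)-\frac{|x-y|^2}{2R_0^2}-\frac{|x|}{R_0}
\]
exceeds $20\ell_1$, and let $(x,y)$ be a maximizer. Then $|x|\le3tR_0$, $\ft(x)\le3t$, and $p=(y-x)/R_0^2$ satisfies $H(p)\le1$. There is no nucleus in $(x+\Box_{2R_0})\times[1,\ft(x)+2\ell]$, since otherwise $u(y)\le\ft(x)+5\ell_1$.

Varying $x$, we find $(1+\epsilon)\ft(x')\ge(1+\epsilon)\ft(x)+p\cdot(x'-x)-3$ on $x+\Box_{R_0}$. Let $e=p/|p|$, or any unit vector if $p=0$. Then $\mc S_j\cap(x+\Box_{R_0})\subset x+\bb H_e$ for
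\[
j=\Big(\Big\lfloor\ft(x)-\frac{\ell}{(1+\epsilon)v(e)}\Big\rfloor-4\Big)_+ ,
\]
where we use $\mc S_0=\varnothing$. Proposition \ref{planar}(b) gives a contradiction.
\end{proof}

\smallskip\noindent{\bf Proof of Theorem \ref{main}.} Partition space-time into cubes of side $\ell_1$. The \emph{core} of a cube consists of its points at distance more than $10\rho$ from its boundary. The events that the cores contain a nucleus are independent and have the same probability. Write this probability as $1-\exp(-I\ell_1^3)$. A union bound, and independence at distance $10\rho$, give
\begin{equation}\label{Iq}
c\,q\rho^{-3}\le I\le2q .
\end{equation}
Nuclei whose time indices differ by at least two are independent, so the lower bound improves to $I\ge c\,q\rho^{-2}$. Set
\[
I_h=I/T,\qquad v_h=v/T .
\]
The two limits in the theorem follow from Proposition \ref{rules} and $\rho=e^{o(N)}$.

Couple a Poisson process $\Pi$ of intensity $I$ with the nuclei, so that $\Pi$ meets a cube if and only if the core of that cube contains a nucleus. Fix sites $x_i$ and steps $j_i\in[e^{\epsilon N/2},e^{O(N)}]$. Let $t=\max_ij_i$, and put
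\[
P_*=P[\exists i:X(\eta_{j_i},x_i)=1],\qquad P_\pm=\mathbf P[\exists i:u_\Pi(x_i)\le(1\pm\epsilon/2)j_i].
\]
Since $v\ge1/2$,
\begin{equation}\label{size}
P_\pm\ge1-\exp(-cIt^3).
\end{equation}
In particular, negligible errors are $o(P_\pm)$. By \eqref{Iq}, so is $\rho^2q$.

The hypothesis of Lemma \ref{double}(a) always holds in this coupling. Applied with $\epsilon/4$, the lemma shows that $u_\Pi(x_i)\le(1-\epsilon/2)j_i$ implies $\ft(x_i)\le j_i-N^2$. Then $\eta_{j_i}=U_{j_i}$ on $x_i+\Box_{N^2}$. By \eqref{r3}, $P_*\ge(1-o(1))P_-$.

We next show that $P_*\le(1+o(1))P_+$. This follows from \eqref{size} if $It^3>\rho$, so suppose that $It^3\le\rho$. The probability that one of the regions $(x_i,0)+\mc D$ contains a nucleus outside the cores is at most
\[
Cn\,q\,\frac{\rho}{\ell_1}\,t^3R_0^2\le Cn\,It^3\rho^{-3}=o(P_+).
\]
Outside this event Lemma \ref{double}(b) applies. So $u_\Pi(x_i)>(1+\epsilon/2)j_i$ implies $\ft(x_i)>j_i+2\rho$. By \eqref{r1}, $\eta_{j_i}=L_{j_i}$ on $x_i+\Box_{N^2}$, and the bound follows from \eqref{r3}.

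Finally, order the times $t_i$ and apply Lemma \ref{censor} to $g_i=1-X(\cdot,x_i)$. Take
\[
j_i-j_{i-1}=\Big\lceil\frac{t_i-t_{i-1}}T\Big\rceil\quad\text{and}\quad j_i-j_{i-1}=\Big\lfloor\frac{t_i-t_{i-1}}{(1+h)T}\Big\rfloor
\]
for the upper and the lower bound, respectively. In both cases $j_iT/t_i\to1$. \qed

\smallskip\noindent{\bf Proof of Theorem \ref{dilute}.} In the previous proof we may delete the points of $\Pi$ in the cubes which meet none of the regions $(x_i,0)+\mc D$, since Lemma \ref{double} and \eqref{size} still apply. At least two points remain with probability at most $C(nIt^3R_0^2)^2$. This is $o(It^3)$, because now $It^3\le e^{-2\epsilon N}$.

When exactly one point remains, the events defining $P_\pm$ say that it lies in a union of cones. These cones are contained in the regions, and their total volume is at least $ct^3$. Multiplying the times by $1\pm\epsilon'$ changes the volume of their union by a factor $1+O(n\epsilon')$. The tolerance in the definition of $P_\pm$ may be taken arbitrarily small, which gives the result. \qed

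\smallskip\noindent{\bf Proof of Corollary \ref{kjma}.} The arrival time $u_\Pi$ is at most the minimum of the arrival times of the single nuclei. If $H$ is convex, this minimum is a subsolution, because it satisfies $H(\nabla w)\le1$ almost everywhere \cite{bcd}. The two functions then coincide. The probability that $\Pi$ misses $\bigcup_i\mc C_h(x_i,t_i)$ is $e^{-J_h}$. It changes by $O(n\epsilon')$ when the times are multiplied by $1\pm\epsilon'$. Apply Theorem \ref{main} with $\epsilon'$ and let $\epsilon'\downarrow0$. \qed

\end{document}
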